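\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Convergence of Nash equilibria in submodular games]{Convergence of Nash equilibria in submodular games with many players and several mean field equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

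\begin{abstract}
We prove that the open-loop Nash equilibria of a submodular $N$-player stochastic differential game converge, along the whole sequence, to a single deterministic mean field equilibrium. This holds for every initial law outside a set that meets each line of diagonal translates in at most countably many points. The mean field game may have many equilibria, and it need not have a potential or a finite dimensional reduction. The underlying result is a vanishing viscosity theorem for the master equation on the Wasserstein space, with viscosity $1/N$, which remains valid after shocks have formed and comes with an algebraic rate. The proof is probabilistic and interpolates between games with different numbers of players.
\end{abstract}

\maketitle

\section{Introduction}

The simplest equation with the behaviour studied in this paper is Burgers' equation
\begin{equation}\label{eq:burgers}
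\partial_tv+v\,\partial_xv=0\quad\text{in }[0,1)\times\R,\qquad v(1,\cdot)=g .
\end{equation}
When $g$ increases steeply, several characteristics pass through the same point. Adding the term $\frac1{2N}\partial_{xx}v$ restores a smooth solution, and the limit $N\to\infty$ keeps one characteristic at almost every point. The classical proofs use that \eqref{eq:burgers} is a conservation law, or that $v$ is the derivative of the value function of a control problem.

Tangpi \cite{Tangpi} proposed to carry vanishing viscosity over to the space of probability measures by means of backward stochastic differential equations. In his second order equation the measure moves with a prescribed drift, and he points to the selection of equilibria in mean field games \cite{CD,DFT} as a related question. In a game the drift depends on the solution, so that shocks form in the measure variable, and in general there is neither a conservation form nor a control problem. This is the case we treat. The viscosity is the one that the game itself provides, namely the fluctuations of a finite population.

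Let $\cP_2$ be the set of probability measures on $\R^d$ with finite second moment $\|\mu\|_2^2$. We write $\cW_1,\cW_2$ for the Wasserstein distances and give $\cP_2$ the topology of $\cW_2$. Put $m_x:=\frac1N\sum_j\delta_{x_j}$ for $x\in(\R^d)^N$, and let $\cP^N$ be the set of such measures. Player $j\le N$ controls
\[
\diff X^j_s=a^j_s\diff s+\diff W^j_s ,
\]
where the $W^j$ are independent Brownian motions and the $X_0^j$ are i.i.d.\ with law $\mu$, independent of the noise. The controls are square integrable and progressive for the filtration generated by all of these. With $m^N_s:=m_{X_s}$, and $m_s^{N,-j}$ the empirical measure of the other players, player $j$ maximizes
\[
\E\Big[G(X^j_1,m_1^{N,-j})+\int_0^1F(X^j_s,m_s^{N,-j})-L(X^j_s,a^j_s)\diff s\Big].
\]
Other horizons and noise intensities reduce to this case by scaling. Set
\[
H(y,p):=\sup_a\big(a\cdot p-L(y,a)\big),\qquad b:=\partial_pH,\quad h:=\partial_yH,\quad f:=\partial_yF,\quad g:=\partial_yG .
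\]
Inequalities between vectors or matrices are meant entrywise. We write $\mu\preceq\mu'$ if these are the laws of random vectors $Y\le Y'$. The vector $(1,\dots,1)$ is denoted by $\one$ in any dimension, and $T_r\mu$ is the translate of $\mu$ by $r\one$. Our assumptions, in which $\ell\ge 1$ is arbitrary, are the following.
\begin{itemize}
\item[$(A1)$] $L(y,a)=\sum_{k=1}^dL_k(y_k,a_k)$. Each $L_k$ is $C^2$, its derivatives of order one and two are bounded on every strip $\R\times[-R,R]$, and
\[
\partial^2_aL_k\ge1/\ell,\qquad |L_k|\le\ell(1+a^2),\qquad|\partial_yL_k|\le\ell(1+|a|).
\]
\item[$(A2)$] $F$ and $G$ are continuous, with $F(0,\cdot)$ and $G(0,\cdot)$ bounded. The gradients $f$ and $g$ exist, are bounded, and are Lipschitz continuous for the distance $|y-y'|+\cW_1(\mu,\mu')$.
\item[$(A3)$] $f_k(y,\mu)$ and $g_k(y,\mu)$ are nondecreasing in $\mu$ and in $y_l$ for $l\ne k$.
\end{itemize}
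Condition $(A3)$ says that the costs $-F$ and $-G$ are submodular: players gain from moving in the same direction as the others. It is the standard setting for coordination problems, where multiple equilibria are typical \cite{DFFN}.

By Pontryagin's principle, an open-loop Nash equilibrium satisfies $a^j=b(X^j,Y^j)$, where
\begin{equation}\label{eq:nash}
\begin{cases}
\diff X^j_s=b(X^j_s,Y^j_s)\diff s+\diff W^j_s,\\[2pt]
Y^j_s=\E\big[g(X^j_1,m_1^{N,-j})+\int_s^1h(X^j_q,Y^j_q)+f(X^j_q,m_q^{N,-j})\diff q\,\big|\,\cF_s\big].
\end{cases}
\end{equation}
This system has a unique solution, see Section \ref{sec:prelim}. The solution is an equilibrium when $L$ is convex and $F,G$ are concave in $y$. In general it is the only candidate.

Given a flow of measures $m=(m_s)_{s\in[t,1]}$, H\"older continuous for $\cW_1$, let $v[m]$ be the gradient of the value function of a single player facing $m$. It is the bounded solution of
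\begin{equation}\label{eq:v}
\partial_sv+\tfrac12\Delta v+(b(y,v)\cdot\partial_y)v+h(y,v)+f(y,m_s)=0,\qquad v(1,\cdot)=g(\cdot,m_1).
\end{equation}
The flow is a \emph{mean field equilibrium} from $(t,\mu)$ if $m_t=\mu$ and $m$ is the flow of laws of a solution to $\diff X_s=b(X_s,v[m](s,X_s))\diff s+\diff W_s$. Here is our first main result.

\begin{theorem}\label{thm:nash}
Assume $(A1)$, $(A2)$ and $(A3)$. There is a meagre set $\cS_0\subset\cP_2$, which meets every line $\{T_r\mu:r\in\R\}$ in at most countably many points, with the following property. For every $\mu\notin\cS_0$ there is a mean field equilibrium $m$ from $(0,\mu)$ such that the solution of \eqref{eq:nash} satisfies, as $N\to\infty$,
\[
\sup_{s\le1}\cW_2(m^N_s,m_s)\to0\ \text{ in probability},\qquad \sup_{s\le1}\E\big|Y^1_s-v[m](s,X^1_s)\big|\to0 .
\]
\end{theorem}

The selected equilibrium is a characteristic of a particular solution of the master equation. Consider
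\begin{equation}\label{eq:master}
\begin{cases}
\partial_t\cV+\frac12\Delta_y\cV+(b(y,\cV)\cdot\partial_y)\cV+h(y,\cV)+f(y,\mu)\\[2pt]
\quad+\displaystyle\int\Big[\big(b(z,\cV(t,z,\mu))\cdot\partial_\mu\big)\cV(z)+\tfrac12\mathrm{div}_z\partial_\mu\cV(z)+\tfrac1{2N}\mathrm{Tr}\,\partial^2_\mu\cV(z,z)\Big]\mu(\diff z)=0,\\[2pt]
\cV(1,y,\mu)=g(y,\mu).
\end{cases}
\end{equation}
Without the term in $1/N$ this is the master equation for the gradient of the value. With that term it closes on $\cP^N$, where the integral equals $\sum_j[b(x_j,\cV(t,x_j,m_x))\cdot\partial_{x_j}+\frac12\Delta_{x_j}]\cV(t,y,m_x)$. Let $\cV_N$ be the bounded classical solution of this finite dimensional semilinear parabolic system, which the usual fixed point argument provides.

\begin{theorem}\label{thm:PDE}
Assume $(A1)$, $(A2)$ and $(A3)$. There are bounded Borel functions $V^-\le V^+$ from $[0,1]\times\R^d\times\cP_2$ to $\R^d$, Lipschitz continuous in $y$, such that the following hold with $\cS_t:=\{\mu:V^-(t,\cdot,\mu)\ne V^+(t,\cdot,\mu)\}$.
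\begin{itemize}
\item[(i)] $\cS_t$ is meagre and meets every line $\{T_r\mu:r\in\R\}$ in at most countably many points.
\item[(ii)] If $\cP^N\ni\mu_N\to\mu\notin\cS_t$, then $\cV_N(t,y,\mu_N)\to V^+(t,y,\mu)$. There are $C,\kappa>0$, depending only on the data, such that for all $N,t,y$ and $\mu\in\cP^N$,
\[
\int_0^1\big|\cV_N-V^\pm\big|(t,y+r\one,T_r\mu)\diff r\le C(1+\|\mu\|_2^2)N^{-\kappa}.
\]
\item[(iii)] $V^-$ and $V^+$ solve the inviscid equation along characteristics. That is, from every $(t,\mu)$ there are mean field equilibria $m^-\preceq m^+$ with $v[m^\pm](s,\cdot)=V^\pm(s,\cdot,m^\pm_s)$ for all $s\in[t,1]$. They coincide if and only if $\mu\notin\cS_t$.
\end{itemize}
Theorem \ref{thm:nash} holds with this set $\cS_0$ and $m=m^+=m^-$. For $\mu\in\cS_0$, every limit in law of $m^N$ lies almost surely between $m^-$ and $m^+$.
\end{theorem}

Both theorems are proved in Section \ref{sec:limit}. Convergence of Nash equilibria is well understood under monotonicity or smallness conditions that force uniqueness \cite{CDLL,LT}. Without them, compactness arguments show that subsequential limits are weak, possibly random, equilibria \cite{Fischer,Lacker}. They do not say whether the sequence converges; see \cite{ICM} for a survey of this problem. Convergence was obtained for two-state models in \cite{CDFP,BZ}, and for linear-quadratic models that reduce to the empirical mean in \cite{DFT,CeDi}. Selection by vanishing noise in other reduced or potential models is studied in \cite{CD,GM,Graber}.

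The closest work is that of Daudin, Jackson and Seeger \cite{DJS}. They ask whether the $N$-player equilibria have a limit, and answer the question for submodular games \emph{that have a potential}. When the associated control problem has a unique and stable optimizer, they show that it is the limit, with an explicit rate. The hypotheses of their main theorem imply $(A1)$--$(A3)$, and Theorem \ref{thm:nash} removes the potential.

The difficulty is that there is then no candidate for the limit. Submodular games have extremal equilibria and extremal solutions of the master equation \cite{DFFN,MZ}, but these need not be selected \cite{DJS}. Nor does monotonicity single out a weak solution: Lions and Seeger \cite{LS} show that, already for \eqref{eq:burgers}, different regularizations select different monotone solutions.

We therefore prove directly that the sequence is Cauchy. We place a game with $N$ players next to a game with $N'$ players and move the weight in the empirical measure continuously from one group to the other. This borrows the idea of interpolating between system sizes from Guerra and Toninelli \cite{GT}. As in the adjoint method of Evans \cite{Evans}, the derivative in the weight is an expectation against the solution of a linearized equation. That solution can be exponentially large in $N$, so the expectation could be dominated by noise for which the law of large numbers fails. The main new estimate, Theorem \ref{thm:key}, shows that this does not happen after averaging the initial condition over a segment in the direction $\one$. The sign of the derivatives and the comparison with a translated solution come from \cite{LS,DJS}; such translation arguments go back to the theory of global games \cite{FMP}.

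We do not treat closed-loop equilibria, and we make no attempt to optimize $\kappa$. The conjecture of \cite{DJS} for potential games that are not submodular remains open.

Section \ref{sec:key} proves the averaged estimate, and Section \ref{sec:limit} derives the two theorems from it. Section \ref{sec:which} identifies the limit for potential games, and for a class of games without a potential in which it follows a risk dominance rule.

\section{An averaged stability estimate}\label{sec:key}

\subsection{Preliminaries}\label{sec:prelim}
By $(A1)$, $b_k$ and $h_k$ depend only on $(y_k,p_k)$ and are bounded by $C(1+|p_k|)$. On strips they are Lipschitz continuous and $\partial_pb_k$ is bounded away from zero. Gronwall's inequality bounds the backward components of all our systems by a constant that depends only on this growth and on the bounds for $f$ and $g$. Modifying $b$ and $h$ outside a large strip and enlarging $\ell$, we may thus assume
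\begin{equation}\label{eq:bh}
b_k,h_k\text{ are $\ell$-Lipschitz},\qquad\partial_pb_k\ge1/\ell,\qquad|b_k|+|h_k|\le\ell(1+|p_k|).
\end{equation}

Let $M\ge1$ and $n:=Md$. Points of $\R^n$ are written $x=(x_1,\dots,x_M)$, their scalar coordinates are indexed by $\alpha$ or $\gamma$, and $\av{x}:=\frac1n\sum_\alpha x_\alpha$. An \emph{admissible system} consists of functions $b,h$ satisfying \eqref{eq:bh} and Lipschitz maps $\mathsf f,\mathsf g:\R^d\times\R^n\to\R^d$ such that
\begin{equation}\label{eq:adm}
|\mathsf f|+|\partial_y\mathsf f|\le\ell,\qquad\partial_{y_l}\mathsf f_k\ge0\ \ (l\ne k),\qquad0\le\partial_{x_\gamma}\mathsf f_k\le\ell/M,
\end{equation}
and likewise for $\mathsf g$. We put $\mathbf f_j(x):=\mathsf f(x_j,x)$ and $\mathbf g_j(x):=\mathsf g(x_j,x)$, and let $b,h$ act on each particle separately. Constants $C,c>0$ depend only on $d$ and $\ell$, unless stated otherwise, and never on $M$.

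We use the following case of Delarue's theorem \cite{Delarue}. Suppose that the coefficients of
\begin{equation}\label{eq:fbsde}
\diff X_s=b(X_s,Y_s)\diff s+\diff W_s,\qquad Y_s=\E\Big[\mathbf g(X_1)+\int_s^1h(X_q,Y_q)+\mathbf f(X_q)\diff q\,\Big|\,\cF_s\Big]
\end{equation}
are Lipschitz continuous, bounded in $x$ and of linear growth in $p$. Then there is a unique solution from every initial condition, and $Y_s=u(s,X_s)$ for a bounded continuous function $u$ that is Lipschitz in $x$. This covers \eqref{eq:nash} as well. Call the system \emph{smooth} if all derivatives of positive order of its coefficients are bounded. In that case parabolic regularity shows that $u$ has bounded derivatives of all orders, and
\begin{equation}\label{eq:u}
\cL u+h(x,u)+\mathbf f=0,\qquad u(1,\cdot)=\mathbf g,\qquad\cL:=\partial_t+b(x,u)\cdot D+\tfrac12\Delta .
\end{equation}
For an admissible system $|u_\alpha|\le C$.

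For a smooth system let $\beta:=\partial_pb(x,u)$, a diagonal matrix with entries in $[1/\ell,\ell]$. Along the solution $X$ started from $(t,x)$, define $\Gamma$ by
\[
\dot\Gamma_s=\Gamma_s\big(Du\,\beta+\partial_ph\big)(s,X_s),\qquad\Gamma_t=I .
\]
If $\mathsf f$ and $\mathsf g$ depend affinely on a parameter $w$, differentiating \eqref{eq:u} and applying It\^o's formula gives
\begin{equation}\label{eq:linear}
\partial_wu(t,x)=\E\Big[\Gamma_1\partial_w\mathbf g(X_1)+\int_t^1\Gamma_s\partial_w\mathbf f(X_s)\diff s\Big].
\end{equation}
A superscript $r$ indicates that $X$ starts from $(t,x+r\one)$. The Brownian motion $W$, normalized by $W_t=0$, is the same for all $r$.

\begin{theorem}\label{thm:key}
There is $K_0\ge2$, depending only on $d$ and $\ell$, with the following property. Consider a smooth admissible system, a point $(t,x)$ and $K\ge K_0$, and suppose that
\begin{equation}\label{eq:strict}
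\partial_{x_\gamma}\mathsf g_k(y,x')\ge\frac1{nK^2}\quad\text{for all }\gamma,k,y,\text{ whenever }|\av{x'-x}|\le3K .
\end{equation}
Let $\Phi=\Phi(W)$ be a continuous functional with values in $[0,1]$ that is $\ell'M^{-1/2}$-Lipschitz in Cameron--Martin directions. Then, for every $\alpha$,
\[
\int_0^1\E\big[(\Gamma^r_1\one)_\alpha\,\Phi\big]\diff r\le K^C\big(\E[\Phi]+M^{-1/4}\big),
\]
where $C$ depends only on $d,\ell$ and $\ell'$.
\end{theorem}

\subsection{Estimates for admissible systems}
Consider a smooth system and put $A:=Du+\lambda I$. Differentiating \eqref{eq:u} gives
\begin{equation}\label{eq:A}
\cL A+A\beta A+AD_1+D_2A+F^0+F^1=0,\qquad A(1,\cdot)=G^0+G^1 .
\end{equation}
Here $D_1:=\partial_yb-\lambda\beta$ and $D_2:=\partial_ph-\lambda\beta$ are diagonal. The matrices $F^1,G^1$ collect the derivatives of $\mathsf f,\mathsf g$ in their second argument, so their entries lie in $[0,\ell/M]$. The matrices
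\[
F^0:=\mathrm{diag}\big(\partial_y\mathsf f(x_j,x)\big)+\partial_yh+\lambda^2\beta-\lambda(\partial_yb+\partial_ph),\qquad G^0:=\mathrm{diag}\big(\partial_y\mathsf g(x_j,x)\big)+\lambda I
\]
are block diagonal, with $d\times d$ blocks. We fix $\lambda\le C$ so large that $F^0,G^0\ge I$. If $J_s$ is the Jacobian matrix of $x\mapsto X_s$, then
\begin{equation}\label{eq:GJ}
\dot\Gamma=\Gamma(A\beta+D_2),\qquad\dot J=(\beta A+D_1)J .
\end{equation}

\begin{lemma}\label{lem:structure}
For a smooth admissible system, $A=P+R$ with $P$ block diagonal and
\begin{equation}\label{eq:bounds}
0\le P_{\alpha\gamma}\le C,\qquad0\le R_{\alpha\gamma}\le\frac CM(A\one)_\alpha\le C .
\end{equation}
The matrix $R$ solves
\begin{equation}\label{eq:R}
\cL R+R\beta R+R(\beta P+D_1)+(P\beta+D_2)R+F^1=0,\qquad R(1,\cdot)=G^1 .
\end{equation}
If $\Gamma^0,J^0$ solve \eqref{eq:GJ} with $P$ in place of $A$, starting from $I$, then
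\begin{equation}\label{eq:Rrep}
R(t,x)=\E\Big[\Gamma_1G^1J^0_1+\int_t^1\Gamma_sF^1J^0_s\diff s\Big]=\E\Big[\Gamma^0_1G^1J_1+\int_t^1\Gamma^0_sF^1J_s\diff s\Big].
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda'\le C$ larger than $\|D_1\|_\infty+\|D_2\|_\infty$, and regard $X$ and $\beta$ as given. By \eqref{eq:A}, $A$ is a fixed point of
\[
B\mapsto\E\Big[e^{-\lambda'(1-t)}(G^0+G^1)+\int_t^1e^{-\lambda'(s-t)}\big(B\beta B+BD_1+D_2B+\lambda'B+F^0+F^1\big)\diff s\Big].
\]
This map preserves nonnegativity and is order preserving on nonnegative matrices. Its iterates from zero converge to $A$ on a time interval whose length depends only on $\|A\|_\infty$ and the coefficients. Repeating this on successive intervals gives $A\ge0$.

Now drop $F^1$ and $G^1$ from the map. The iterates from zero are then block diagonal, increasing, and below $A$ on all of $[0,1]$. Let $P$ be their limit. It solves \eqref{eq:A} without $F^1,G^1$, and it has bounded derivatives by parabolic regularity. Since $u_\alpha$ and $\cL u_\alpha$ are bounded by $C$, It\^o's formula for $u_\alpha^2$ gives $\E\int_t^1|Du_\alpha|^2\diff s\le C$. The fixed point equation and $0\le P\le A$ then give $P_{\alpha\gamma}\le C$. Subtracting the equations yields \eqref{eq:R} for $R:=A-P\ge0$, and It\^o's formula for $\Gamma RJ^0$ and $\Gamma^0RJ$ yields \eqref{eq:Rrep}.

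The matrices $\Gamma,J,\Gamma^0,J^0$ are nonnegative, and they are nondecreasing in $s$ after multiplication by $e^{\lambda's}$. The last two are block diagonal with bounded entries. Hence $R_{\alpha\gamma}\le\frac CM\E[(\Gamma_1\one)_\alpha]$. The drift of $\Gamma A\one$ is at most $\lambda'\Gamma A\one$, and $A(1,\cdot)\one\ge\one$, so $\E[\Gamma_1\one]\le CA\one$.

It remains to show that $\Theta:=\sup_{t,x,\alpha}(A\one)_\alpha\le CM$. Write $\partial_\one:=\sum_\gamma\partial_{x_\gamma}$. Since $A\ge0$, we have $|b\cdot Du_\alpha|\le C(1+\Theta)$. The heat semigroup satisfies $|\partial_\one e^{s\Delta/2}\varphi|\le\sqrt{n/s}\,\|\varphi\|_\infty$, and $|\partial_\one\mathbf g_\alpha|\le C$. Duhamel's formula on $[t,(t+\varepsilon)\wedge1]$ gives
\[
\Theta\le C+C\sqrt{n/\varepsilon}+C\sqrt{n\varepsilon}\,(1+\Theta).
\]
Choose $\varepsilon=c/n$.
\end{proof}

In particular, the row sums of $\Gamma$ and the column sums of $J$ lie in $[c,e^{CM}]$. The next lemma is a probabilistic form of the comparison in \cite{LS,DJS}.

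\begin{lemma}[Comparison lemma]\label{lem:comp}
Consider an admissible system, $\delta\in(0,1]$ and an event $\mathcal N$. Let $\diff X=a\diff s+\diff W$, and let $Y$ be a bounded semimartingale with bounded drift $-\varphi$. Suppose that $|a-b(X,Y)|\le\delta\one$ entrywise and that
\[
\varphi\le h(X,Y)+\mathbf f(X)+(\delta+2\ell1_{\mathcal N})\one,\qquad Y_1\le\mathbf g(X_1)+(\delta+2\ell1_{\mathcal N})\one .
\]
Then
\[
Y_s\le u(s,X_s+C\delta\one)+\big(C\delta+e^{CM}\PP(\mathcal N|\cF_s)\big)\one .
\]
The symmetric statement for lower bounds also holds.
\end{lemma}

\begin{proof}
Assume first that the system is smooth. Let
\begin{equation}\label{eq:rho}
\dot\rho=-C_1(\rho+\sigma+\delta),\quad\dot\sigma=-C_2(\rho+\sigma+\delta),\qquad\rho(1)=0,\quad\sigma(1)=\delta,
\end{equation}
and $U_s:=u(s,X_s+\rho\one)+\sigma\one-Y_s$. Evaluate $u$ and $Du$ at $(s,X_s+\rho\one)$. Then
\[
a-b(X+\rho\one,u)=-\tilde\beta U+e,\qquad|e_\alpha|\le C_1(\rho+\sigma+\delta),
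\]
with $\tilde\beta$ diagonal, bounded and nonnegative. This fixes $C_1$. The entries of $\dot\rho\one+e$ lie in $[2\dot\rho,0]$ and $Du\ge-\lambda I$, so $Du(\dot\rho\one+e)\le2\lambda|\dot\rho|\one$. By It\^o's formula, for $C_2$ large the drift of $U$ is at most
\[
-(Du\,\tilde\beta+\tilde D)U+2\ell1_{\mathcal N}\one,
\]
where $\tilde D$ is a bounded diagonal matrix of difference quotients of $h$. Also $U_1\ge-2\ell1_{\mathcal N}\one$. The solution of $\dot{\tilde\Gamma}=\tilde\Gamma(Du\,\tilde\beta+\tilde D)$, $\tilde\Gamma_s=I$, is nonnegative with row sums at most $e^{CM}$. It\^o's formula for $\tilde\Gamma U$ gives $U_s\ge-e^{CM}\PP(\mathcal N|\cF_s)\one$. The claim follows, because $\rho,\sigma\le C\delta$ and $u+\lambda x$ is nondecreasing.

For a general system, mollify the coefficients, which preserves admissibility. The smooth case, applied to the solution of \eqref{eq:fbsde}, shows together with \eqref{eq:bounds} that the fields of the mollified systems converge uniformly to $u$. The conclusion passes to the limit.
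\end{proof}

Add to an admissible system one more particle, with its own Brownian motion, on which the second argument of $\mathsf f$ and $\mathsf g$ does not depend. We call it the \emph{probe}. By uniqueness the other components of the field do not change. Let $\mathsf v(t,y,x)$ be the component of the probe when it is at $y$.

\begin{lemma}\label{lem:probe}
The function $\mathsf v_k$ is $C$-Lipschitz in $y$, and it is nondecreasing in $x$ and in $y_l$ for $l\ne k$. Moreover $|u_j(t,x)-\mathsf v(t,x_j,x)|\le CM^{-1/4}$ for all $j$.
\end{lemma}

\begin{proof}
By uniform approximation we may assume that the system is smooth. Lemma \ref{lem:structure} for the enlarged system gives the first assertions, and
\begin{equation}\label{eq:probe}
0\le\partial_{x_\gamma}\mathsf v_k\le\frac CM(1+\partial_\one\mathsf v_k),
\end{equation}
with $\partial_\one$ acting on $x$. Let $\delta:=M^{-1/4}$. Let $\mathsf v^\delta$ be the convolution of $\mathsf v$ in $y$ with the probability density proportional to $\exp(-\sqrt{1+|y/\delta|^2})$. The gradient of this density is bounded by $1/\delta$ times the density.

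Put $\bar u(t,x):=\mathsf v^\delta(t,x_j,x)$. The equation of the probe and its Lipschitz bound in $y$ give
\[
|\cL(\bar u-u_j)|\le C(|\bar u-u_j|+\delta)+\sum_l\big|\partial_{y_l}\partial_{x_{j,l}}\mathsf v^\delta(t,x_j,x)\big| .
\]
By \eqref{eq:probe} the last sum is at most $\frac C{M\delta}(1+|\partial_\one\bar u|)\le C\delta(1+|D\bar u|)$. In particular $|\cL\bar u|\le C(1+|D\bar u|)$, so It\^o's formula for $|\bar u|^2$ gives $\E\int_t^1|D\bar u|^2\diff s\le C$. Therefore
\[
\|(\bar u-u_j)(t,\cdot)\|_\infty\le C\delta+C\int_t^1\|(\bar u-u_j)(s,\cdot)\|_\infty\diff s .
\]
Gronwall's inequality and $|\mathsf v^\delta-\mathsf v|\le C\delta$ finish the proof.
\end{proof}

\subsection{Proof of the averaged estimate}
For every realization of the noise,
\begin{equation}\label{eq:pathwise}
\int_0^1\av{J^r_1\one}\diff r=\av{X^{r=1}_1-X^{r=0}_1}\le C,
\end{equation}
because the drift is bounded. So the theorem would be immediate with $\av{J\one}$ in place of $(\Gamma\one)_\alpha$. But the products in \eqref{eq:GJ} are ordered in opposite ways, and $A$ is not symmetric. We show that the two growth exponents, each of which can be of order $M$, differ by at most order $\sqrt M$ under the relevant measure. Gaussian concentration can absorb a loss of this size.

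\begin{proof}[Proof of Theorem \ref{thm:key}]
We write $O_K(z)$ for a quantity bounded in absolute value by $K^Cz$. Positive numbers are called \emph{comparable} if their ratios are $O_K(1)$. Products of vectors are entrywise, and $\|z\|^2:=\av{z^2}$. For fixed $M$ and $K$ all the integrands below are bounded, so that the stochastic integrals are martingales.

\smallskip
\emph{Step 1: Comparability.}
The process $\av{X}$ has bounded drift and diffusion coefficient $n^{-1/2}$. It therefore moves by more than $K$ with probability at most $4e^{-n(K-C)^2/2}$. For $K_0$ large, the contribution of this event to $\E[(\Gamma_1\one)_\alpha]$ or $\E[(\one^\top J_1)_\gamma]$ is less than $1/M$ and less than half of the total. At any starting point $x'$ with $|\av{x'-x}|\le2K$, \eqref{eq:Rrep} and \eqref{eq:strict} now show that $nR_{\alpha\gamma}$ is comparable both to $\E[(\Gamma_1\one)_\alpha]$ and to $\E[(\one^\top J_1)_\gamma]$. Hence all entries of $R$ are comparable there, and $nR_{\alpha\gamma}\ge K^{-C}$.

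Fix $r\in[0,1]$ and drop it from the notation. Let $\tau$ be the first time at which $|\av{X-x}|=2K$, or $\tau=1$ if there is none. Until Step 5 we work on $[t,\tau]$. Put
\[
\eta:=\one^\top\Gamma,\qquad\xi:=J\one,\qquad\theta:=R\one,\qquad\omega^\alpha_\gamma:=nR_{\alpha\gamma}/\theta_\alpha .
\]
Thus $\omega^\alpha$ is the $\alpha$-th row of $R$, normalized to have average one, and $K^{-C}\le\theta_\alpha\le CM$. With two time indices for the propagators, variation of constants gives
\begin{gather*}
\Gamma_s-\Gamma^0_s=\int_t^s\Gamma_qR_q\beta_q\Gamma^0_{q,s}\diff q=\int_t^s\Gamma^0_qR_q\beta_q\Gamma_{q,s}\diff q,\qquad
J_s-J_s^0=\int_t^sJ^0_{q,s}\beta_qR_qJ_q\diff q .
\end{gather*}
These three formulas show, in turn, that the entries of $\eta$, those of $\Gamma\one$, and those of $\xi$ are comparable among themselves. By \eqref{eq:GJ} and \eqref{eq:R}, entrywise,
\begin{equation}\label{eq:dyn}
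\dot\eta=\eta R\beta+O_K(\eta),\qquad\dot\xi=\beta R\xi+O_K(\xi),\qquad\cL R=-R\beta R+O_K(R).
\end{equation}
In particular, with $\zeta_\alpha:=D\log\theta_\alpha\in\R^n$,
\begin{equation}\label{eq:theta}
\diff\theta_\alpha=\theta_\alpha\big[\big(-\av{\omega^\alpha\beta\theta}+O_K(1)\big)\diff s+\zeta_\alpha\cdot\diff W\big].
\end{equation}

\smallskip
\emph{Step 2: A change of measure.}
The row vector $\eta R$ has drift $-\eta R(\beta P+D_1)-\eta F^1$. Therefore $Z:=\av{\eta R}=\av{\eta\theta}$ satisfies
\[
\diff Z=Z(\mathsf a\diff s+\zeta\cdot\diff W),\qquad-K^C\le\mathsf a\le C,\qquad\zeta:=\frac1n\sum_\alpha\pi_\alpha\zeta_\alpha,\quad\pi:=\frac{\eta\theta}{Z}.
\]
Define $\Q$ by $\diff\Q/\diff\PP=Z_\tau Z_t^{-1}\exp(-\int_t^\tau\mathsf a\diff s)$. Then $\diff W^\Q:=\diff W-\zeta\diff s$ is a $\Q$-Brownian motion up to $\tau$. If $ZU$ has $\PP$-drift $Z\varphi$, then $U$ has $\Q$-drift $\varphi-\mathsf aU$. In particular
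\[
\bar\omega:=\frac{\eta R}{Z}=\frac1n\sum_\alpha\pi_\alpha\omega^\alpha
\]
has $\Q$-drift $O_K(1)$. On $\{\tau=1\}$ we have $(\Gamma_1\one)_\alpha\le K^C\av{\eta_1}\le K^CZ_1$. With the first paragraph of Step 1, this gives
\begin{equation}\label{eq:reduce}
\E[(\Gamma_1\one)_\alpha\Phi]\le K^CZ_t\,\E^\Q[\Phi]+1/M .
\end{equation}

\smallskip
\emph{Step 3: The rows of $R$ follow one slowly moving direction.}
Let $\tilde\eta_s:=\one^\top+\int_t^s\eta A\diff q$. Since $\dot\eta=\eta A\beta+\eta D_2$ with $\beta,D_2$ diagonal,
\begin{equation}\label{eq:tilde}
c\,\tilde\eta\le\eta\le C\tilde\eta,\qquad\text{with constants that do not depend on }K .
\end{equation}
Put $\nu:=\tilde\eta/\av{\tilde\eta}$ and $\varrho:=Z/\av{\tilde\eta}$. Then $\varrho\le CM$, $\varrho$ is comparable to every $\theta_\alpha$, and
\[
\dot\nu=\varrho(\bar\omega-\nu)+O_K(1).
\]
The process $\|\nu\|^2-2\av{\nu\bar\omega}$ is $O_K(1)$, and its $\Q$-drift is $-2\varrho\|\bar\omega-\nu\|^2+O_K(1)$. Hence
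\begin{equation}\label{eq:track}
\E^\Q\int_t^\tau\varrho\|\bar\omega-\nu\|^2\diff s\le K^C .
\end{equation}

Next, $\Upsilon_\alpha:=\theta_\alpha\|\omega^\alpha\|^2=n\sum_\gamma R_{\alpha\gamma}^2/\sum_\gamma R_{\alpha\gamma}$ is a convex function of the $\alpha$-th row of $R$. Its derivative in the direction of the $\gamma$-th row is
\[
\theta_\gamma\big(2\av{\omega^\alpha\omega^\gamma}-\|\omega^\alpha\|^2\big)=\Upsilon_\gamma-\theta_\gamma\|\omega^\alpha-\omega^\gamma\|^2 .
\]
Apply It\^o's formula to $\av{\eta\Upsilon}$, using \eqref{eq:dyn}. The second order terms are nonnegative by convexity, and the terms $\eta_\alpha R_{\alpha\gamma}\beta_\gamma\Upsilon_\gamma$ cancel. So the $\Q$-drift of $\av{\eta\Upsilon}/Z$ is at least
\[
\frac1{n^2}\sum_{\alpha,\gamma}\pi_\alpha\omega^\alpha_\gamma\beta_\gamma\theta_\gamma\|\omega^\alpha-\omega^\gamma\|^2-K^C\ \ge\ K^{-C}\varrho\,\frac1n\sum_\alpha\|\omega^\alpha-\bar\omega\|^2-K^C .
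\]
This process is $O_K(1)$ as well. Combining this with \eqref{eq:track}, we find that $\mathcal D:=\frac1n\sum_\alpha\|\omega^\alpha-\nu\|^2$ satisfies $\E^\Q\int_t^\tau\varrho\mathcal D\diff s\le K^C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:error}
\E^\Q\int_t^\tau\mathcal E\diff s\le K^C\sqrt M,\qquad\mathcal E:=1+\varrho\sqrt{\mathcal D}.
\end{equation}
Note also that $\|\dot\nu\|=O_K(\mathcal E)$.

\smallskip
\emph{Step 4: The two growth rates.}
Since $(R\xi)_\alpha=\theta_\alpha\av{\omega^\alpha\xi}$, \eqref{eq:dyn} gives
\begin{equation}\label{eq:rate1}
\frac{\diff}{\diff s}\log\av{\nu\xi}=\av{\nu\beta\theta}+O_K(\mathcal E).
\end{equation}
By \eqref{eq:theta},
\[
\diff(\nu_\alpha\theta_\alpha)=\nu_\alpha\theta_\alpha\big[(-\av{\nu\beta\theta}+\varepsilon_\alpha)\diff s+\zeta_\alpha\cdot\diff W\big],\qquad\av{|\varepsilon|}=O_K(\mathcal E).
\]
Put $\tilde\pi:=\nu\theta/\av{\nu\theta}$ and $\tilde\zeta:=\frac1n\sum_\alpha\tilde\pi_\alpha\zeta_\alpha$. It\^o's formula yields
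\begin{equation}\label{eq:rate2}
\diff\log\frac Z{\av{\nu\theta}}=\Big(\av{\nu\beta\theta}+\tfrac12|\zeta-\tilde\zeta|^2+O_K(\mathcal E)\Big)\diff s+(\zeta-\tilde\zeta)\cdot\diff W^\Q .
\end{equation}

We have to bound the quadratic term. By \eqref{eq:tilde}, $\pi\le C_3\tilde\pi$ with $C_3$ independent of $K$. Jensen's inequality then gives
\[
|\zeta-\tilde\zeta|^2\le C_3\mathcal I,\qquad\mathcal I:=\frac1n\sum_\alpha\tilde\pi_\alpha|\zeta_\alpha-\tilde\zeta|^2 .
\]
The entropy $S:=\av{\tilde\pi\log\tilde\pi}$ lies in $[0,C\log K]$. From
\[
\diff\tilde\pi_\alpha=\tilde\pi_\alpha\Big[(\varepsilon_\alpha-\av{\tilde\pi\varepsilon})\diff s+(\zeta_\alpha-\tilde\zeta)\cdot\big(\diff W^\Q+(\zeta-\tilde\zeta)\diff s\big)\Big]
\]
we get, with $\Sigma:=\frac1n\sum_\alpha\tilde\pi_\alpha\log\tilde\pi_\alpha\,(\zeta_\alpha-\tilde\zeta)$,
\[
\diff S=\big(\tfrac12\mathcal I+\Sigma\cdot(\zeta-\tilde\zeta)+O_K(\mathcal E)\big)\diff s+\Sigma\cdot\diff W^\Q .
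\]
Since $|\Sigma\cdot(\zeta-\tilde\zeta)|\le\frac14\mathcal I+C_3|\Sigma|^2$, the process $e^{2C_3S}\in[1,K^C]$ has $\Q$-drift at least $\frac12C_3\mathcal I-K^C\mathcal E$. By \eqref{eq:error}, $\E^\Q\int_t^\tau\mathcal I\diff s\le K^C\sqrt M$. Subtracting \eqref{eq:rate1} from \eqref{eq:rate2}, we conclude that
\[
\E^\Q\log\frac{Z_\tau}{\av{\nu\theta}_\tau\av{\nu\xi}_\tau}\le K^C\sqrt M .
\]
Now $\av{\nu\theta}\le CM$, $Z_t\ge K^{-C}$ and $\av{\nu\xi}_\tau\le K^C\av{\xi_1}$. Thus
\begin{equation}\label{eq:entropy}
\E^\Q\Big[\log\frac{\diff\Q}{\diff\PP}-\log\av{J_1\one}\Big]\le K^C\sqrt M .
\end{equation}

\smallskip
\emph{Step 5: Averaging.}
Gaussian concentration \cite{Ledoux} states that $\E[e^{a(\Phi-\E\Phi)}]\le e^{a^2\Lambda^2/2}$ for all $a\in\R$ when $\Phi$ is $\Lambda$-Lipschitz in Cameron--Martin directions. Take $a:=M^{3/4}$ and $\Phi':=\Phi-\E\Phi-\ell'^2M^{-1/4}$, so that $\E[e^{a\Phi'}]\le1$. By \eqref{eq:pathwise}, the function $\Xi_r:=\E[\av{J^r_1\one}e^{a\Phi'}]$ satisfies $\int_0^1\Xi_r\diff r\le C$. Jensen's inequality and \eqref{eq:entropy} give
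\[
a\,\E^{\Q^r}[\Phi']\le K^C\sqrt M+\log\Xi_r .
\]
Multiply by $Z_t^r$ and use $Z^r_t\log\Xi_r\le\Xi_r+Z^r_t\log(CM)$. Because $u$ is bounded,
\[
\int_0^1Z^r_t\diff r\le\int_0^1\av{A(t,x+r\one)\one}\diff r\le C .
\]
Hence $\int_0^1Z_t^r\,\E^{\Q^r}[\Phi]\diff r\le K^C(\E\Phi+M^{-1/4})$, and \eqref{eq:reduce} completes the proof.
\end{proof}

\section{The limit of many players}\label{sec:limit}

Let $V^N(t,y,m_x)$ be the field of the probe for the system with $N$ particles and
\begin{equation}\label{eq:model}
\mathsf f(y,x)=f(y,m_x),\qquad\mathsf g(y,x)=g(y,m_x).
\end{equation}
This system is admissible by $(A2)$ and $(A3)$, and by symmetry $V^N$ is well defined on $\cP^N$. We first prove that $V^N$ converges, and then transfer the result to \eqref{eq:master} and \eqref{eq:nash}.

\subsection{Interpolation between two games}
The drift of the particles depends on the noise in a way that we do not control. We therefore need a law of large numbers that is uniform in the drift. Treating the particles as pathwise functions of the noise is an idea of Tanaka \cite{Tanaka}.

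Let $\mathcal B$ be the set of Borel maps $B:[t,1]\times\R^d\to\R^d$ that are bounded by $C_0$ and $C_0$-Lipschitz in space. For $x\in(\R^d)^N$, let $X^{j,B}$ solve $X_s=x_j+\int_t^sB(q,X_q)\diff q+W^j_s$, and put $\mu^B_s:=\frac1N\sum_j\mathrm{law}(X_s^{j,B})$.

\begin{lemma}\label{lem:LLN}
The functional $\Phi_x:=\sup_{B\in\mathcal B}\sup_s\cW_1(m_{X^B_s},\mu^B_s)$ is continuous, is $CN^{-1/2}$-Lipschitz in Cameron--Martin directions, and satisfies
\[
\E[\Phi_x]\le C(1+\|m_x\|_2^2)N^{-1/(2d+5)} .
\]
Here $C$ depends only on $d$ and $C_0$.
\end{lemma}

\begin{proof}
Each $X^{j,B}$ is a $C$-Lipschitz function of $W^j$ in the supremum norm, uniformly in $B$. This gives the first two claims. By duality, $\Phi_x$ is the supremum of $\frac1N\sum_j(\varphi(X^{j,B}_s)-\E\varphi(X^{j,B}_s))$ over $B$, $s$ and $1$-Lipschitz $\varphi$ with $\varphi(0)=0$.

Fix $\varepsilon\in(0,1]$ and divide $[t,1]$ into $\lceil\varepsilon^{-3}\rceil$ equal steps. Replace $X^{j,B}$ by the Euler scheme that uses the time average of $B$ on each step, and replace $s$ by a neighbouring grid point. Then replace these averages and $\varphi$ by elements of $\varepsilon$-nets of their classes, for the supremum norm on the ball of radius $1/\varepsilon$. Such nets can be chosen with at most $\exp(C\varepsilon^{-2d})$ elements \cite{KT}.

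This leaves at most $\exp(C\varepsilon^{-2d-3})$ functionals of $(x_j,W^j)$, each of them $C$-Lipschitz in $W^j$. By Gronwall's inequality the error made in $\varphi(X^{j,B}_s)$ is at most
\[
C\sup_{|s-s'|\le\varepsilon^3}|W^j_s-W^j_{s'}|+C\varepsilon(1+|x_j|+\|W^j\|_\infty)^2 .
\]
The second term also covers the paths that may leave the ball. The error has mean at most $C\varepsilon(1+|x_j|^2)$. For each of the finitely many functionals, the centred average over $j$ is sub-Gaussian with variance parameter $C/N$. The maximum of these averages thus has mean at most $C(\varepsilon^{-2d-3}/N)^{1/2}$. Take $\varepsilon=N^{-1/(2d+5)}$.
\end{proof}

\begin{proposition}\label{prop:cauchy}
There are $C,\kappa>0$ such that, for all $N\le N'$, $\mu\in\cP^N$, $\mu'\in\cP^{N'}$ and $(t,y)$,
\[
\int_0^1\big|V^N(t,y+r\one,T_r\mu)-V^{N'}(t,y+r\one,T_r\mu')\big|\diff r\le C\cW_1(\mu,\mu')^\kappa+C\big(1+\|\mu\|_2^2+\|\mu'\|_2^2\big)N^{-\kappa}.
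\]
\end{proposition}

\begin{proof}
It suffices to treat $N'\le2N$. Indeed $\cP^N\subset\cP^{2N}\subset\cdots$, so we can first double $N$ repeatedly with $\mu$ fixed, and the errors form a geometric series.

Take $M:=1+N+N'$ particles with positions $\mathbf x=(x_0,x,x')$. Let $\mathbf x^*=(y,x^*,x'^*)$ with $m_{x^*}=\mu$ and $m_{x'^*}=\mu'$. Fix a smooth nondecreasing function $\chi$, equal to the identity on $[-3,3]$ and constant near $\pm\infty$. For $w\in[0,1]$ and large $K\ge K_0$ put
\begin{align*}
\mathsf f^w(z,\mathbf x)&:=(1-w)f(z,m_x)+wf(z,m_{x'}),\\
\mathsf g^w(z,\mathbf x)&:=(1-w)g(z,m_x)+wg(z,m_{x'})+K^{-1}\chi\big(\av{\mathbf x-\mathbf x^*}/K\big)\one .
\end{align*}
Mollify $b$, $h$ and the terms involving $f$ and $g$, with uniform error at most $1/(NK)$. We obtain smooth systems that satisfy \eqref{eq:strict} and are admissible with a constant independent of $N$, $w$ and $K$. Let $u^w$ be their fields.

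At $w=0$ the coefficients are within $C/K$ of those of a system in which particle $0$ is a probe for \eqref{eq:model}. Lemma \ref{lem:comp} then places $V^N(t,y+r\one,T_r\mu)$ between $u_0^0(t,\mathbf x^*+(r\pm C/K)\one)\pm C\one/K$. The function $r\mapsto u^0_0(t,\mathbf x^*+r\one)+\lambda r\one$ is nondecreasing and $u_0^0$ is bounded, so
\begin{equation}\label{eq:end}
\int_0^1|V^N(t,y+r\one,T_r\mu)-u^0_0(t,\mathbf x^*+r\one)|\diff r\le C/K .
\end{equation}
The same holds at $w=1$ with $N'$ and $\mu'$.

Now fix $w$ and $r$, and let $\mathbf X=(X^0,X,X')$ start from $\mathbf x^*+r\one$. By Lemma \ref{lem:probe}, every particle follows the same random vector field $b(z,\mathsf v(s,z,\mathbf X_s))$, up to an error $CN^{-1/4}$. For each realization, this field translated by $r\one$ is an element $B$ of $\mathcal B$, for a fixed $C_0$. The flows $\mu^B$ and $\mu'^B$ stay within distance $C\cW_1(\mu,\mu')$ of each other. Gronwall's inequality therefore gives
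\[
\sup_s\cW_1(m_{X_s},m_{X'_s})\le\Phi_{x^*}+\Phi_{x'^*}+C\big(\cW_1(\mu,\mu')+N^{-1/4}\big).
\]
Let $\Phi$ be the minimum of $1$ and the right hand side. It is a functional of the noise that depends on neither $r$ nor $w$. Along $\mathbf X$, the entries of $\partial_w\mathbf f$ and $\partial_w\mathbf g$ are bounded by $C\Phi$. Since $0\le\Gamma_s\le C\Gamma_1$, formula \eqref{eq:linear}, Theorem \ref{thm:key} and Lemma \ref{lem:LLN} yield
\[
\int_0^1|\partial_wu^w_0(t,\mathbf x^*+r\one)|\diff r\le K^C\varepsilon,\qquad\varepsilon:=\cW_1(\mu,\mu')+\big(1+\|\mu\|_2^2+\|\mu'\|_2^2\big)N^{-1/(2d+5)} .
\]
Integrate in $w$ and add the two errors \eqref{eq:end}. The integral in the statement is then at most $C/K+K^C\varepsilon$. For small $\varepsilon$ choose $K=\varepsilon^{-1/(C+1)}$. Otherwise the boundedness of $V^N$ and $V^{N'}$ suffices.
\end{proof}

\subsection{Vanishing viscosity for the master equation}
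Define, componentwise,
\[
V^+(t,y,\mu):=\lim_{\delta\downarrow0}\,\sup\big\{V^N(t,y,\mu'):N>1/\delta,\ \mu'\in\cP^N,\ \cW_2(\mu,\mu')<\delta\big\},
\]
and define $V^-$ with an infimum. These functions are bounded and Borel. In $\mu$, $V^+$ is upper and $V^-$ is lower semicontinuous. Both inherit from Lemma \ref{lem:probe} the Lipschitz bound and the monotonicity in $y$.

\begin{lemma}\label{lem:order}
If $r>0$ and $T_r\mu\preceq\mu'$, then $V^+(t,y,\mu)\le V^-(t,y,\mu')$.
\end{lemma}

\begin{proof}
Let $\mu_i\in\cP^{N_i}$ and $\mu'_i\in\cP^{N'_i}$ converge to $\mu$ and $\mu'$, with $N_i,N_i'\to\infty$. Approximate an ordered coupling of $\mu$ and $\mu'$ in $\cW_2$ by the empirical measure of $N_i'$ pairs $(z_j,z'_j)$ with $z_j+r\one\le z'_j$. Match the atoms $x'_j$ of $\mu'_i$ optimally with the $z_j'$, and let $\tilde\mu_i$ have the atoms $x_j'-z'_j+z_j$. Then $\tilde\mu_i\to\mu$ and $T_r\tilde\mu_i\preceq\mu'_i$.

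For $0<\delta<r\wedge1$, Lemma \ref{lem:probe} and Proposition \ref{prop:cauchy} give, as $i\to\infty$,
\begin{align*}
V^{N_i}(t,y,\mu_i)&\le\frac1\delta\int_0^\delta V^{N_i}(t,y+q\one,T_q\mu_i)\diff q+C\delta\one\\
&\le\frac1\delta\int_0^\delta V^{N'_i}(t,y+q\one,T_q\tilde\mu_i)\diff q+C\delta\one+o(1)\le V^{N'_i}(t,y,\mu'_i)+C\delta\one+o(1).
\end{align*}
The two sequences and $\delta$ are arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PDE}(i) and (ii)]
Fix $y$, $k$ and $\varepsilon>0$. The set of $\mu$ with $(V_k^+-V_k^-)(t,y,\mu)\ge\varepsilon$ is closed. By Lemma \ref{lem:order} and boundedness it meets every line in finitely many points, so it is nowhere dense. The set $\cS_t$ is the union of these sets over $k$ and rational $y,\varepsilon$. This proves (i).

Statement (ii) holds for $V^N$ in place of $\cV_N$. The convergence is immediate from the definition of $V^\pm$. The rate follows from Proposition \ref{prop:cauchy} with $\mu'=\mu$ and $N'=2^iN\to\infty$, using (i) and dominated convergence. It is therefore enough to show that, with $\delta:=N^{-1/4}$,
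\begin{equation}\label{eq:sandwich}
V^N(t,y,T_{-C\delta}\mu)-C\delta\one\le\cV_N(t,y,\mu)\le V^N(t,y,T_{C\delta}\mu)+C\delta\one .
\end{equation}

Let $u$ and $\mathsf v$ belong to a mollification of \eqref{eq:model} with error at most $\delta$. With $\rho,\sigma$ as in \eqref{eq:rho}, put
\[
U(t,y,x):=\mathsf v(t,y,x+\rho\one)+\sigma\one-\cV_N(t,y,m_x).
\]
Apply to $U$ the differential operator $\cL_N$ that acts on $\cV_N$ in \eqref{eq:master}, with its drifts frozen. The nonnegative matrix $\partial_{x_j}\mathsf v$ is multiplied by
\[
\dot\rho\one+b\big(x_j,\cV_N(t,x_j,m_x)\big)-b\big(x_j+\rho\one,u_j(t,x+\rho\one)\big)+O(\delta).
\]
By Lemma \ref{lem:probe}, for $C_1$ large this is at most $C\|U^-(t)\|_\infty\one$, where $U^-$ is the negative part. The other terms are treated as in Lemma \ref{lem:comp}. For $C_2$ large we obtain
\[
\cL_NU+BU\le C_N\|U^-(t)\|_\infty\one,\qquad U(1)\ge0,
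\]
with a bounded $d\times d$ matrix $B$ that is nonnegative off the diagonal. The Feynman--Kac formula gives $\|U^-(t)\|_\infty\le C_N\int_t^1\|U^-(s)\|_\infty\diff s$, so $U\ge0$. Removing the mollification proves the upper bound in \eqref{eq:sandwich}. The lower bound is symmetric.
\end{proof}

\subsection{Convergence of the equilibria}
A \emph{limit trajectory} from $(t,\mu)$ is a pair $(X,W)$ with the following properties. The process $W$ is a Brownian motion on $[t,1]$, independent of $X_t\sim\mu$. Almost surely $X-W$ is Lipschitz continuous and, with $m_s:=\mathrm{law}(X_s)$,
\[
b\big(X_s,V^-(s,X_s,m_s)\big)\le\tfrac{\diff}{\diff s}(X_s-W_s)\le b\big(X_s,V^+(s,X_s,m_s)\big)\quad\text{for a.e. }s .
\]
No adaptedness is required. We call $m$ a \emph{limit flow}.

\begin{lemma}\label{lem:traj}
If $(X,W)$ and $(X',W)$ are limit trajectories with $X'_t=X_t+r\one$ and $r>0$, then $X'_s\ge X_s+cr\one$ for all $s$. Consequently any limit flows $m$ from $(t,\mu)$ and $m'$ from $(t,T_r\mu)$ satisfy $T_{cr}m_s\preceq m'_s$.
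\end{lemma}

\begin{proof}
The essential infimum of $\min_k(X_s'-X_s)_k$ is continuous in $s$. As long as it is positive, Lemma \ref{lem:order} gives $V^+(s,\cdot,m_s)\le V^-(s,\cdot,m'_s)$. The map $B(y):=b(y,V^+(s,y,m_s))$ is Lipschitz, and $B_k$ is nondecreasing in $y_l$ for $l\neq k$. So, on that time interval,
\[
\tfrac{\diff}{\diff s}(X'-X)_k\ge B_k(X')-B_k(X)\ge-C(X'-X)_k .
\]
The infimum therefore stays above $re^{-C}$. The second claim follows by gluing the two laws along $(X_t,W)$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\diff X^j=b(X^j,Y^j)\diff s+\diff W^j$ for $j\le N$, with $X^j_t$ i.i.d.\ of law $\mu$ and independent of the noise. Suppose that
\begin{equation}\label{eq:approx}
V^N(s,X^j_s,T_{-\delta_N}m^N_s)-\delta_N\one\le Y^j_s\le V^N(s,X_s^j,T_{\delta_N}m_s^N)+\delta_N\one
\end{equation}
for all $j$ and $s$, where $\delta_N\to0$ in probability. Then the set of limit flows from $(t,\mu)$ is not empty, and its distance to $m^N$ in the metric $\sup_s\cW_2$ tends to zero in probability.
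\end{lemma}

\begin{proof}
Along a subsequence of any given subsequence, almost surely $\delta_N\to0$ and the empirical measure of $(X^j_t,W^j)$ converges in $\cW_2$ to the product of $\mu$ and Wiener measure. Fix such a realization. The paths $X^j-X^j_t-W^j$ are uniformly Lipschitz, so the empirical measures of $(X^j,W^j)$ are relatively compact for $\cW_2$ on path space.

Consider a limit point, with time marginals $m_s$. Every pair of paths in its support is a uniform limit of pairs $(X^{j_N},W^{j_N})$. Integrate their drifts over an arbitrary interval, and use \eqref{eq:approx}, the definition of $V^\pm$ and Fatou's lemma. This shows that the limit point is the law of a limit trajectory.
\end{proof}

We also use an elementary stability estimate. The solution $v=v[m]$ of \eqref{eq:v} is $C$-Lipschitz in $y$, by Duhamel's formula. Suppose that $(X,Y)$ satisfies the equations \eqref{eq:nash} of one player, with a random flow $\tilde m$ in place of $m^{N,-j}$. It\^o's formula for $v(s,X_s)$ and Gronwall's inequality give
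\begin{equation}\label{eq:stab}
\sup_s\E|Y_s-v(s,X_s)|\le C\,\E\big[1\wedge\sup_s\cW_1(\tilde m_s,m_s)\big].
\end{equation}
In particular $\|v[\tilde m]-v[m]\|_\infty\le C\sup_s\cW_1(\tilde m_s,m_s)$ for deterministic flows.

\begin{proof}[Proof of Theorem \ref{thm:PDE}(iii)]
By Lemma \ref{lem:probe}, the system \eqref{eq:model} satisfies \eqref{eq:approx}. So for each $r\in\R$ we can choose a limit flow $m^r$ from $(t,T_r\mu)$. By Lemma \ref{lem:traj} the functions $r\mapsto\int\one\cdot y\,m^r_s(\diff y)$ are increasing. Call $r$ \emph{regular} if they are continuous at $r$ for all rational $s$. All but countably many $r$ are regular. Ordered measures $\nu\preceq\nu'$ satisfy $\cW_1(\nu,\nu')\le\int\one\cdot y\,(\nu'-\nu)(\diff y)$. Lemma \ref{lem:traj} thus shows that, for regular $r$, $m^r$ is the only limit flow from $(t,T_r\mu)$.

Fix a regular $r$ and put $v^r:=v[m^r]$. By Lemma \ref{lem:compact}, the system \eqref{eq:model} started from i.i.d.\ samples of $T_r\mu$ has $m^N\to m^r$. By \eqref{eq:stab}, its particles are asymptotically equal to independent diffusions with drift $b(y,v^r)$. Hence $m^r$ is a mean field equilibrium. Applying \eqref{eq:stab} to a probe started from $(s,y)$ gives $V^N(s,y,m^N_s)\to v^r(s,y)$ in probability, so that
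\begin{equation}\label{eq:vr}
V^-(s,\cdot,m^r_s)\le v^r(s,\cdot)\le V^+(s,\cdot,m^r_s).
\end{equation}

Let $X^r$ be the diffusion with drift $b(y,v^r)$ started from $X_t+r\one$, with the same $X_t\sim\mu$ and $W$ for all regular $r$. By \eqref{eq:vr} these are limit trajectories. Lemmas \ref{lem:traj} and \ref{lem:order} show that $X^r$ and $v^r$ are nondecreasing in $r$. Let $X^\pm$ be the limits of $X^r$ as $r\to0^\pm$, and $m^\pm$ their flows. The convergence is uniform in time and holds in $L^2$, since the differences are bounded and uniformly Lipschitz. Thus $v^r\to v^\pm:=v[m^\pm]$ uniformly, $m^\pm$ are equilibria, and $v^-\le v^+$. By Lemma \ref{lem:traj},
\begin{equation}\label{eq:between}
m^-\preceq m\preceq m^+\quad\text{for every limit flow $m$ from }(t,\mu).
\end{equation}
For $r>0$ we have $T_{cr}m^+_s\preceq m^r_s$. Lemma \ref{lem:order} and \eqref{eq:vr} give $V^+(s,\cdot,m_s^+)\le v^r(s,\cdot)\le V^+(s,\cdot,m^r_s)$. Letting $r\downarrow0$ and using upper semicontinuity, we get $v^+(s,\cdot)=V^+(s,\cdot,m_s^+)$. The argument for $v^-$ is symmetric.

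If $m^+=m^-$, it follows that $\mu\notin\cS_t$. Conversely, let $\mu\notin\cS_t$ and $Y^\pm_s:=v^\pm(s,X_s^\pm)$. We have $X^+\ge X^-$ and $Y^+-Y^-\ge-C_4(X^+-X^-)$, where $C_4$ is the Lipschitz constant of $v^+$. The function
\[
\varphi(s):=\E\big[\one\cdot\big(Y^+_s-Y^-_s+(C_4+1)(X^+_s-X^-_s)\big)\big]
\]
therefore bounds $\E|X^+_s-X^-_s|+\E|Y^+_s-Y^-_s|$ up to a constant. The equations for $(X^\pm,Y^\pm)$ give $\varphi'\le C\varphi$. Since $\mu\notin\cS_t$, $\varphi(t)=0$. Hence $X^+=X^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nash} and of the last part of Theorem \ref{thm:PDE}]
Let $(X,Y)$ solve \eqref{eq:nash}, and let $\mathcal N$ be the event that $|X^j_s|>3N^{2/3}$ for some $j$ and $s$. Outside $\mathcal N$ we have $\cW_1(m_s^{N,-j},m^N_s)\le CN^{-1/3}$. So Lemma \ref{lem:comp} applies in both directions, for the system \eqref{eq:model} and $\delta=CN^{-1/3}$.

Since $\mu\in\cP_2$, the event $\{\max_j|X^j_0|\le N^{2/3}\}$ has probability tending to one. On it, $\PP(\mathcal N|\cF_0)\le CNe^{-cN^{4/3}}$, because the drifts are bounded. By Doob's inequality, $e^{CN}\sup_s\PP(\mathcal N|\cF_s)\to0$ in probability. Lemmas \ref{lem:comp} and \ref{lem:probe} now give \eqref{eq:approx}. The assertions on $m^N$ follow from Lemma \ref{lem:compact} and \eqref{eq:between}, and the assertion on $Y^1$ follows from \eqref{eq:stab}.
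\end{proof}

\section{The selected equilibrium in two classes of games}\label{sec:which}

For potential games we recover the selection principle of \cite{DJS}. We lose their rate, but we need neither stability of the optimizer nor smoothness of the data.

\begin{proposition}
In addition to $(A1)$--$(A3)$, suppose that $f=\partial_\mu\mathfrak F$ and $g=\partial_\mu\mathfrak G$. Then, for every $\mu$, both $m^-$ and $m^+$ are optimal flows for the problem of maximizing
\[
\mathfrak G(\mathrm{law}(X_1))+\int_0^1\mathfrak F(\mathrm{law}(X_s))-\E[L(X_s,a_s)]\diff s,\qquad\diff X=a\diff s+\diff W,\quad X_0\sim\mu .
\]
If the optimal flow is unique, then $\mu\notin\cS_0$ and the Nash equilibria converge to it.
\end{proposition}

\begin{proof}
The system \eqref{eq:model} is the optimality system for the joint control of $N$ particles with rewards $N\mathfrak F(m_x)$ and $N\mathfrak G(m_x)$. Its unique solution is therefore optimal, and does at least as well as $N$ independent copies of any given control. Start from $T_r\mu$ with $r$ regular, divide by $N$ and let $N\to\infty$. By \eqref{eq:stab} and the law of large numbers, $m^r$ is optimal. The reward of a fixed control is continuous in $r$, so we may let $r\to0^\pm$.
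\end{proof}

We finish with threshold games. Let $L=\frac12|a|^2$ and $F=0$. Suppose, besides $(A2)$ and $(A3)$, that for some $c_-<c_+$
\[
g(\cdot,\mu)=g^\downarrow\ \text{ if }\int\psi\diff\mu\le c_-,\qquad g(\cdot,\mu)=g^\uparrow\ \text{ if }\int\psi\diff\mu\ge c_+ .
\]
Here $g^\downarrow$, $g^\uparrow$ and $\partial_y\psi$ are bounded together with all their derivatives, and the components of $g^\uparrow-g^\downarrow$ and $\partial_y\psi$ are bounded below by a positive constant. An example is $g=g^\downarrow+\chi(\int\psi\diff\mu)(g^\uparrow-g^\downarrow)$ with $\chi$ increasing from $0$ to $1$. It has a potential only if $g^\uparrow-g^\downarrow$ is a multiple of $\partial_y\psi$.

Let $v^\uparrow$ and $v^\downarrow$ solve \eqref{eq:v} with terminal values $g^\uparrow$ and $g^\downarrow$. Let $\Psi(t,y):=\E[\psi(\bar X_1)\,|\,\bar X_t=y]$, where $\bar X$ is the diffusion with the \emph{averaged} drift $\frac12(v^\uparrow+v^\downarrow)$.

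\begin{proposition}\label{prop:risk}
If $\int\Psi(t,\cdot)\diff\mu>c_+$, then $V^\pm(t,\cdot,\mu)=v^\uparrow(t,\cdot)$, and the selected equilibrium is the flow generated by $v^\uparrow$. If $\int\Psi(t,\cdot)\diff\mu<c_-$, the same holds with $v^\downarrow$.
\end{proposition}

\begin{proof}
We treat the first case, the second being symmetric. By Lemma \ref{lem:structure} with $M=1$, the Jacobian matrices of $v^\uparrow$ and $v^\downarrow$ are bounded, and nonnegative off the diagonal. The linear equations satisfied by $w:=v^\uparrow-v^\downarrow$ and $\partial_y\Psi$ then give $w\ge c\one$ and $\partial_y\Psi\ge c\one$. Constants may now depend on $\psi$, $g^\uparrow$ and $g^\downarrow$.

Fix $\varepsilon>0$. For $x\in(\R^d)^N$ put
\[
\phi:=\int\Psi(s,\cdot)\diff m_x-c_+-\varepsilon(2-s),\qquad\Lambda:=\frac{\int w\cdot\partial_y\Psi\diff m_x}{\int|\partial_y\Psi|^2\diff m_x},\qquad\pi:=\frac1{1+e^{-N\Lambda\phi}} .
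\]
For the particles and the probe set $\underline u_j:=v^\downarrow(s,x_j)+\pi\,w(s,x_j)$, and let $\underline\cL:=\partial_s+\underline u\cdot D+\frac12\Delta$. We have $c\le\Lambda\le C$, $|\underline\cL\Lambda|\le C$, $|D\Lambda|\le CN^{-1/2}$, and
\[
\underline\cL\phi=\varepsilon+(\pi-\tfrac12)\int w\cdot\partial_y\Psi\diff m_x,\qquad|D\phi|^2=\frac1N\int|\partial_y\Psi|^2\diff m_x .
\]
By the choice of $\Lambda$, the terms in $\pi-\frac12$ cancel to leading order in
\[
\underline\cL\pi=\pi(1-\pi)\big[N\underline\cL(\Lambda\phi)+(\tfrac12-\pi)N^2|D(\Lambda\phi)|^2\big].
\]
The equations for $v^\uparrow$ and $v^\downarrow$ then yield
\[
\underline\cL\,\underline u_j=\pi(1-\pi)\big[N\Lambda\varepsilon\,w(s,x_j)+O(1+N|\phi|+N\phi^2)\big].
\]
For large $N$ the bracket is positive where $|\phi|\le c\varepsilon$. Elsewhere $\pi(1-\pi)\le e^{-cN|\phi|}$, so the right hand side tends to zero uniformly. At $s=1$ either $g(\cdot,m_x)=g^\uparrow$ or $\phi\le-\varepsilon$. Since $g^\downarrow\le g\le g^\uparrow$ by $(A3)$, in both cases $\underline u_j\le g(x_j,m_x)+o(1)$.

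Apply Lemma \ref{lem:comp} to the diffusion with drift $\underline u$. It gives $\underline u_0\le V^N(t,x_0,T_{\delta_N}m_x)+\delta_N\one$ with $\delta_N\to0$. Taking $\varepsilon$ small, we obtain $V^+(t,\cdot,\mu)\ge v^\uparrow(t,\cdot)$. The same holds at $T_{-r}\mu$ for small $r>0$, so $V^-(t,\cdot,\mu)\ge v^\uparrow(t,\cdot)$ by Lemma \ref{lem:order}. The bound $V^+\le v^\uparrow$ follows from Lemma \ref{lem:comp} and $g\le g^\uparrow$.

Finally, $\int\Psi(s,\cdot)\diff m_s$ increases along the flow generated by $v^\uparrow$. This flow is therefore a limit flow, and by \eqref{eq:between} it is the selected one.
\end{proof}

Put $c_0:=\frac12\inf w\cdot\partial_y\Psi>0$, which does not depend on $c_\pm$. The flows generated by $v^\uparrow$ and $v^\downarrow$ from $(0,\mu)$ are both equilibria whenever $c_+-c_0\le\int\Psi(0,\cdot)\diff\mu\le c_-+c_0$. For a sharp threshold, Proposition \ref{prop:risk} decides between them on all of this range except a strip of width $c_+-c_-$. The players coordinate on the high equilibrium when a population using the average of the two feedbacks would pass the threshold. This is a dynamic counterpart of the risk dominance criterion that arises in global games \cite{CvD,FMP}.

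\end{document}
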